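\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\lie}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\law}{\operatorname{law}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\KL}{\operatorname{KL}}

\title{On the Bernoulli property of Cartan flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf R\'esum\'e}\end{center}
Soient $G$ un groupe alg\'ebrique simple, simplement connexe, sur un corps
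local, et $a\in G$ un \'el\'ement de partie hyperbolique non triviale. Nous
montrons que $a$ est Bernoulli dans toute action ergodique de $G$ pr\'eservant
une probabilit\'e si et seulement si $G$ a la propri\'et\'e (T). Pour une
action donn\'ee, l'ergodicit\'e forte suffit, et cette condition est optimale
\`a \'equivalence faible pr\`es.

\begin{center}{\bf Abstract}\end{center}
Let $G$ be a simply connected simple algebraic group over a local field, and
let $a\in G$ have nontrivial hyperbolic part. We prove that $a$ is Bernoulli in
every ergodic probability preserving action of $G$ if and only if $G$ has
Kazhdan's property (T). For a given action, strong ergodicity suffices, and
this condition is optimal up to weak equivalence. The proof uses no rate of
mixing, and extends to Lie groups and to totally disconnected groups. In
particular, every totally ergodic translation of a finite volume homogeneous
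space of a totally disconnected group is Bernoulli.\footnote{{\bf AMS codes:}
37 A 35, 37 A 17, 22 D 40, 22 D 55. {\bf Keywords:} Bernoulli shifts, Cartan
flows, strong ergodicity, property (T), totally disconnected groups.}

\section{Introduction}

Let $K$ be a local field of any characteristic, $\underline G$ a connected,
simply connected, almost $K$-simple algebraic group over $K$, and
$G=\underline G(K)$. Let $a\in G$ be such that $\Ad a$ has an eigenvalue of
absolute value different from $1$, for instance a diagonal matrix with
unbounded powers in ${\rm SL}_n(K)$. In any probability preserving action of
$G$, the powers of $a$ define a dynamical system, which we call a {\it Cartan
flow}. Our aim is to understand when this system is isomorphic to a Bernoulli
shift.

The question has mostly been studied for the action on $G/\Ga$, with $\Ga$ a
lattice. Ornstein and Weiss \cite{OW1} treated the geodesic flow of hyperbolic
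surfaces. For real groups, Dani \cite{Dan} proved the Bernoulli property when
$\Ad a$ is diagonalizable on its central subspace, and Kanigowski \cite{Kan}
removed this assumption, as Dani had conjectured. Over non-archimedean fields,
uniform lattices lead to subshifts of finite type \cite{Moz}, and
Broise-Alamichel and Paulin \cite{BP} treated all lattices in rank one by
coding the geodesic flow on the quotient of the Bruhat--Tits tree. Beyond
homogeneous spaces, exponential mixing implies the Bernoulli property for
$C^{1+\alpha}$ diffeomorphisms of compact manifolds preserving a smooth measure
\cite{DKR}. On the other hand, building on \cite{Kal,Rud}, Furman and Weiss
\cite{FW} showed that the Cartan flows in ergodic actions of ${\rm SL}_2(\RR)$
and ${\rm SO}(n,1)$ are always K-flows, but are not always Bernoulli. We
determine the groups for which such examples exist (see Section
\ref{sec:rappels} for the definitions).

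\begin{theo}\label{theo:T}
The following assertions are equivalent:
\begin{enumerate}
\item[(1)] $G$ has Kazhdan's property (T);
\item[(2)] $a$ is Bernoulli in every ergodic probability preserving action of $G$;
\item[(3)] $a$ is loosely Bernoulli in every such action.
\end{enumerate}
\end{theo}

Property (T) holds when the $K$-rank is at least $2$, and for the real groups
${\rm Sp}(n,1)$, $n\ge2$, and $F_4^{-20}$, see \cite{BHV}. For these groups,
Ornstein's theorem therefore classifies the Cartan flows of all ergodic actions
by their entropy. The actions are only assumed to be measurable.

Theorem \ref{theo:T} comes from the following statement on a single action.

\begin{theo}\label{theo:dicho}
Let $G$ act ergodically on a probability space $(X,\mu)$, preserving $\mu$.
\begin{enumerate}
\item[(1)] If the action is strongly ergodic, then $a$ is Bernoulli on $X$.
\item[(2)] Otherwise, $X$ has an ergodic extension, weakly contained in $X$, on
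which $a$ is not loosely Bernoulli.
\end{enumerate}
Hence $X$ is strongly ergodic if and only if $a$ is Bernoulli in every ergodic
action weakly contained in $X$.
\end{theo}

Neither part depends on the algebraic structure. Assertion (2) holds for every
locally compact second countable group (Theorem \ref{theo:neg}). Assertion (1)
holds for every product of a Lie group and a totally disconnected group that is
generated by the contraction groups of $a$ and $a^{-1}$, and $a$ may be
replaced by a transformation normalizing the action (Theorem \ref{theo:pos}).
Transitive actions are strongly ergodic, so we obtain a new proof of the
Bernoulli property on $G/\Ga$ for real simple groups. We also obtain the
following extension of the Bernoulli theorem of \cite{BP} for lattices.

\begin{theo}\label{theo:td}
Let $D$ be a totally disconnected, locally compact, second countable group, and
$\Ga$ a closed subgroup such that $D/\Ga$ has an invariant probability measure.
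If all positive powers of an element of $D$ are ergodic on $D/\Ga$, then this
element is Bernoulli on $D/\Ga$.
\end{theo}

This covers lattices, uniform or not, in non-archimedean groups of any rank and
in automorphism groups of trees and buildings. Some tree lattices have no
spectral gap \cite{BL}.

Let us describe the proofs and their sources. Austin's weak Pinsker theorem
\cite{Aus} reduces the Bernoulli property to the following statement (Section
\ref{sec:critere}): any information of small entropy about the time interval
$[0,n]$ is almost independent of the past before time $-\eps n$. The device of
sacrificing $\eps n$ units of time is taken from \cite{Kan,DKR}, where it is
combined with exponential mixing. We use an entropy decrement instead, in the
spirit of \cite{KV}. When one averages along larger and larger pieces of
unstable orbits, there is a scale at which almost no information is lost. At
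this scale the conditional measures are almost invariant under both the stable
and the unstable subgroup, and strong ergodicity forces them to be almost
uniform (Sections \ref{sec:forte} and \ref{sec:pos}). For the converse (Section
\ref{sec:neg}), we transplant Feldman's patterns \cite{Fel} to an arbitrary
group, with almost invariant sets in the role of long runs of a symbol.

\section{Notation and background}\label{sec:rappels}

Probability spaces are standard and logarithms are natural. We write
$\|\cdot\|$ for the total variation norm, so that two probability measures are
at distance at most $2$. Entropy, mutual information and relative entropy are
denoted by $H$, $I$ and $\KL$. For random variables $U,W$, put
$$\beta(U,W)=\|\law(U,W)-\law(U)\otimes\law(W)\|\;.$$

\subsection{Bernoulli and loosely Bernoulli transformations}

A transformation is {\it Bernoulli} if it is isomorphic to the shift on a
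two-sided sequence of independent identically distributed variables. We allow
infinite entropy, and the one point system.

A {\it process} is a stationary sequence $P=(P_t)_{t\in\ZZ}$ with finitely many
values. Its entropy is $h(P)$, and $P_J=(P_t)_{t\in J}$. For two words of length
$n$, let $\bar d$ be the proportion of places where they differ, and let
$\bar f=1-k/n$, where $k$ is the length of a longest common subsequence. These
are distances, and $\bar f\le\bar d$. We use the same symbols for the associated
transportation distances between laws. The process $P$ is {\it very weak
Bernoulli} if for every $\eps>0$ there is $N$ such that
\begin{equation}\label{eq:vwb}
\EE\;\bar d\big(\law(P_{[1,N]}\mid P_{(-\infty,0]}),\,\law(P_{[1,N]})\big)<\eps\;.
\end{equation}
It is {\it loosely Bernoulli} if this holds with $\bar f$ in place of $\bar d$.
A transformation is loosely Bernoulli if the processes defined by all its finite
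partitions are, see \cite{Fel,ORW}. Such a transformation is ergodic.

We shall use the following results.
\begin{itemize}
\item[(O)] A transformation is Bernoulli if there is an increasing sequence of
finite partitions, generating the $\sigma$-algebra, whose processes are very weak
Bernoulli \cite{Orn}. Conversely, all processes of a Bernoulli transformation are
very weak Bernoulli \cite{Orn,OW2}, hence loosely Bernoulli.
\item[(A)] For every ergodic process $P$ and every $\delta>0$, there are
independent processes $Z$ and $B$, which are factors of $P$ and together generate
$P$, such that $h(Z)<\delta$ and the $B_t$ are independent. This is the weak
Pinsker theorem \cite{Aus}; the alphabets may be taken finite by the theorems of
Krieger and Ornstein.
\item[(M)] If $\nu$ is a product measure on words of length $n$, then
$\bar d(\nu',\nu)^2\le\KL(\nu'|\nu)/(2n)$ for every probability measure $\nu'$
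\cite{Mrt}.
\item[(C)] If $\Lambda$ takes finitely many values and $W$ is arbitrary, there is
a variable $\Lambda^*$, a function of $(\Lambda,W)$ and of an independent uniform
variable, which is independent of $W$ and satisfies
$\PP(\Lambda^*\ne\Lambda)=\beta(\Lambda,W)/2$. It is obtained by coupling
$\law(\Lambda\mid W)$ optimally with $\law(\Lambda)$.
\end{itemize}

\subsection{Actions of locally compact groups}

From now on, groups are locally compact and second countable. Actions are
measurable and preserve a probability measure. They are then continuous on the
measure algebra.

Let $G$ act on $(X,\mu)$. A sequence of measurable sets $(E_p)$ is {\it almost
invariant} if $\mu(gE_p\triangle E_p)\to0$ uniformly for $g$ in compact subsets
of $G$. The action is {\it strongly ergodic} if $\mu(E_p)(1-\mu(E_p))\to0$ for
every such sequence. By the theorem of Schmidt and Connes--Weiss (\cite{CW},
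\cite[Theo.~6.3.4]{BHV}), $G$ has property (T) if and only if all its ergodic
actions are strongly ergodic. Thus Theorem \ref{theo:T} follows from Theorem
\ref{theo:dicho}.

An action on $Y$ is {\it weakly contained} in the action on $X$ if the following
holds. For every measurable map $\phi$ from $Y$ to a finite set, every compact
$Q\subset G$ and every $\eps>0$, there is a measurable map $\phi'$ from $X$ to
the same set such that the laws of $(\phi,\phi\circ g)$ and
$(\phi',\phi'\circ g)$ are $\eps$-close for all $g\in Q$. If $X$ is strongly
ergodic, then clearly so is $Y$. Hence the last sentence of Theorem
\ref{theo:dicho} follows from its assertions (1) and (2).

\subsection{Stable, central and unstable subgroups}\label{subsec:scu}

Let $G=L\times D$, with $L$ a real Lie group of dimension $d$ and $D$ totally
disconnected. Either factor may be trivial. Let $\alpha$ be an automorphism of
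$G$ preserving both factors, and $A$ its differential on the Lie algebra $\lie$
of $L$. Fix a left invariant Riemannian metric on $L$. For $g=(g_L,g_D)$, put
$|g|=\min\{1,{\rm dist}(g_L,e)\}$, so that $|\exp Y|\le\|Y\|$ for $Y\in\lie$.

Let $\lie_r\subset\lie$ be the sum of the generalized eigenspaces of $A$ for the
eigenvalues of modulus $r$. Then $[\lie_r,\lie_{r'}]\subset\lie_{rr'}$, and the
norm of $A^i$ on $\lie_r$ is $O((1+|i|)^dr^i)$ for $i\in\ZZ$. Let $L^s,L^c,L^u$
be the connected Lie subgroups with Lie algebras
$$\lie^s=\bigoplus_{r<1}\lie_r\;,\qquad\lie^c=\lie_1\;,\qquad
\lie^u=\bigoplus_{r>1}\lie_r\;.$$
The group $\Ad L^c$ preserves each $\lie_r$. Hence there is $\kappa>0$ such that,
for $i\ge0$ and $h$ in a fixed compact neighbourhood of $e$ in $L^c$,
\begin{equation}\label{eq:normes}
\begin{array}{rcll}
\|A^iY\|&\le&Ce^{-\kappa i}\|Y\|&\text{if }Y\in\lie^s,\\[2pt]
\|A^iY\|&\le&C(1+i)^d\|Y\|&\text{if }Y\in\lie^c,\\[2pt]
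\|A^{-2i}\Ad(h^{-1})A^iY\|&\le&Ce^{-\kappa i}\|Y\|&\text{if }Y\in\lie^u.
\end{array}
\end{equation}
Let $L^\dagger$ be the subgroup generated by $L^s$ and $L^u$, with its topology
of connected Lie group. Its Lie algebra is generated by $\lie^s+\lie^u$, and is
an ideal of $\lie$.

For a compact open subgroup $V$ of $D$, put
$$V_+=\bigcap_{i\ge0}\alpha^i(V)\;,\qquad V_-=\bigcap_{i\ge0}\alpha^{-i}(V)\;.$$
Then $\alpha^{-1}(V_+)\subset V_+$ and $\alpha(V_-)\subset V_-$. By
\cite[Lem.~1]{Wil}, applied in $D\rtimes_\alpha\ZZ$, every compact open subgroup
contains a compact open subgroup $V$ with $V=V_+V_-$. In this case the
convolution of the Haar probability measures of $V_+$ and $V_-$ is that of $V$,
since $V_+\times V_-$ acts transitively on $V$. Finally, let $D_V$ be the open
subgroup generated by the $\alpha^i(V)$, $i\in\ZZ$. It contains every $g\in D$
such that $\alpha^i(g)\to e$ as $i\to+\infty$ or as $i\to-\infty$.

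\section{Strong ergodicity and independence}\label{sec:forte}

In this section $G$ is any group acting on $(X,\mu)$. The first two statements
are well known (see \cite{JS} for the second), and we include their short proofs.

\begin{lemm}\label{lem:transitif}
A transitive action is strongly ergodic.
\end{lemm}

\dem Let $(E_p)$ be almost invariant, and $f$ a continuous compactly supported
probability density on $G$. Then $\|f*1_{E_p}-1_{E_p}\|_1\to0$. The functions
$f*1_{E_p}$ are bounded and equicontinuous on the homogeneous space $X$. So every
subsequence of $(1_{E_p})$ has a subsequence converging in $L^1$. Its limit is an
invariant indicator function, hence is $0$ or $1$. \cqfd

\begin{lemm}\label{lem:lent}
Assume that the action is ergodic and not strongly ergodic. Given a finite
partition $\A$ of $X$, a compact set $Q\subset G$, an integer $m\ge1$ and
$\eps>0$, there is a uniformly distributed map $s:X\to\{1,\dots,m\}$, independent
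of $\A$, such that $\mu(s\circ g\ne s)\le\eps$ for all $g\in Q$.
\end{lemm}

\dem Let $(E_p)$ be almost invariant, with $\mu(E_p)\to c\in(0,1)$. Every weak
limit point of $(1_{E_p})$ in $L^2$ is invariant, hence equal to $c$. Thus $E_p$
is asymptotically independent of any fixed finite partition. Fix a large $r$, and
choose $p_1,\dots,p_r$ successively very large. The partition generated by
$E_{p_1},\dots,E_{p_r}$ is then as nearly $Q$-invariant, and as nearly
independent of $\A$, as we wish. Its atoms have measure at most
$2\max\{c,1-c\}^r$; in particular $\mu$ is nonatomic. Grouping these atoms into
$m$ classes of almost equal measure gives a map which is nearly uniform and nearly
independent of $\A$. A modification on a set of small measure makes both
properties exact. \cqfd

A {\it labelled measure} is a probability measure $\omega$ on $F\times X$, with
$F$ a finite set, whose second marginal is $\mu$. If $(\Lambda,x)$ has law
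$\omega$, we put $\beta(\omega)=\beta(\Lambda,x)$ and $I(\omega)=I(\Lambda;x)$.
Automorphisms of $(X,\mu)$ act on labelled measures through the second
coordinate. They act isometrically, and preserve $\beta$ and $I$. For a
probability measure $\nu$ on $G$, put $\nu*\omega=\int g\omega\,d\nu(g)$.

The next result is uniform in the number of labels. Its proof uses the Gaussian
half-spaces of \cite{CW}.

\begin{prop}\label{prop:etiquettes}
Assume that the action is strongly ergodic. For every $\eta>0$, there are a
compact set $Q\subset G$ and $\theta>0$ such that every labelled measure $\omega$
with $\sup_{g\in Q}\|g\omega-\omega\|\le\theta$ satisfies $\beta(\omega)\le\eta$.
\end{prop}

\dem For $E\subset X$, put $\psi_E(g)=\mu(gE\triangle E)$. By strong ergodicity,
there are a compact set $Q_0$ and $\theta_0>0$ such that
$2\mu(E)(1-\mu(E))\le\eta/(4\pi)$ whenever $\sup_{Q_0}\psi_E\le\theta_0$. Let $W$
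be a compact neighbourhood of $e$ and $Q=Q_0W\cup W$. Integrating
$\psi_E(g)\le\psi_E(gh)+\psi_E(h)$ over $h\in W$, for a left Haar measure, bounds
$\sup_{Q_0}\psi_E$ by a constant times $\int_Q\psi_E$. So there is $C$ such that,
for every $E$,
\begin{equation}\label{eq:scalaire}
2\mu(E)(1-\mu(E))\le\frac{\eta}{4\pi}+C\int_Q\psi_E(g)\,dg\;.
\end{equation}

Let $q_x\in\RR^F$ be the conditional law of the label given $x$. Then
$$\|g\omega-\omega\|=\int\|q_{gx}-q_x\|_1\,d\mu(x)\;,\qquad
\beta(\omega)\le\iint\|q_x-q_{x'}\|_1\,d\mu(x)\,d\mu(x')\;.$$
Let $\angle(x,x')$ be the angle between the Euclidean unit vectors $\sqrt{q_x}$
and $\sqrt{q_{x'}}$. Since
$\|\sqrt q-\sqrt{q'}\|_2^2\le\|q-q'\|_1\le2\|\sqrt q-\sqrt{q'}\|_2$, we have
$$\tfrac12\|q_x-q_{x'}\|_1\le\angle(x,x')\le\tfrac\pi2\|q_x-q_{x'}\|_1^{1/2}\;.$$
Let $\xi$ be a standard Gaussian vector in $\RR^F$. The random set
$E=\{x:\langle\xi,\sqrt{q_x}\rangle>0\}$ separates $x$ from $x'$ with probability
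$\angle(x,x')/\pi$. Taking expectations in (\ref{eq:scalaire}) gives
$$\frac{\beta(\omega)}{2\pi}\le\frac{\eta}{4\pi}
+\frac C2\int_Q\|g\omega-\omega\|^{1/2}\,dg\;.$$
The result follows for $\theta$ small enough. \cqfd

\section{A criterion for the Bernoulli property}\label{sec:critere}

\begin{prop}\label{prop:critere}
Let $P$ be a process with the following property.
\begin{itemize}
\item[$(*)$] For every $\eps\in(0,1)$ there is $\delta>0$ such that, for all
large $n$, every function $\Lambda$ of $P_{[0,n]}$ with $H(\Lambda)\le\delta n$
satisfies $\beta(\Lambda,P_{(-\infty,-\eps n]})\le\eps$.
\end{itemize}
Then $P$ is very weak Bernoulli.
\end{prop}

\dem Applying $(*)$ to $\Lambda=P_{[0,k]}$, with $k$ fixed, shows that $P$ is
mixing. Fix $\eps$, and let $\delta$ be given by $(*)$. Let $Z$ and $B$ be given
by (A), with $h(Z)<\delta/2$. Choose $r$ and a function $\psi$ such that
$$\PP\big(P_0\ne\psi(Z_{[-r,r]},B_{[-r,r]})\big)<\eps\;,$$
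and put $\gamma=\eps/(2r+1)$. Since $Z$ is a factor of $P$, Fano's inequality
allows us to choose $s$ and a function $Z'_0$ of $P_{[-s,s]}$, with values in the
alphabet of $Z$, such that
$$\PP(Z'_0\ne Z_0)<\gamma\;,\qquad H(Z'_0\mid Z_0)<\min\{\delta/2,\gamma^2\}\;.$$
Let $Z'_t$ be its translates. Put $J=[s,n-s]$, $\Lambda=Z'_J$ and
$\Pi=P_{(-\infty,-\eps n]}$. For large $n$ we have
$H(\Lambda)\le H(Z_J)+|J|\,H(Z'_0\mid Z_0)\le\delta n$, hence
$\beta(\Lambda,\Pi)\le\eps$.

Let $W$ be the process $(P,Z,B)$. As $B_J$ is independent of $Z_J$,
$$I(B_J;Z_J,\Pi)=I(B_J;\Pi\mid Z_J)\le I(W_{[0,n]};W_{(-\infty,-1]})\;.$$
The last term equals $H(W_{[0,n]})-(n+1)h(W)$, which is $o(n)$. So, for large $n$,
$$I(B_J;\Lambda,\Pi)\le I(B_J;Z_J,\Pi)+H(\Lambda\mid Z_J)\le2\gamma^2|J|\;.$$
By (M) and Jensen's inequality, the mean $\bar d$-distance between
$\law(B_J\mid\Lambda,\Pi)$ and $\law(B_J)$ is at most $\gamma$. On an extension of
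the probability space, there is therefore a word $B^*$, independent of
$(\Lambda,\Pi)$, with $\EE\,\bar d(B^*,B_J)\le\gamma$. By (C), using a fresh
uniform variable, there is a word $\Lambda^*$ with
$\PP(\Lambda^*\ne\Lambda)\le\eps/2$ such that $\Lambda^*$, $B^*$ and $\Pi$ are
mutually independent.

Define a word $P^*$ indexed by $(-\eps n,n]$ as follows. For
$r+s\le t\le n-r-s$, put $P^*_t=\psi(\Lambda^*_{[t-r,t+r]},B^*_{[t-r,t+r]})$. At
the other places, put a fixed letter. Then $P^*$ is independent of $\Pi$. Adding
the errors due to these other places, to $\psi$, to $Z'$ and $B^*$, and to
$\Lambda^*$, we get for large $n$
$$\EE\,\bar d(P^*,P_{(-\eps n,n]})\le(\eps+o(1))+\eps+2(2r+1)\gamma+\eps/2\le5\eps\;.$$
Hence $\law(P_{(-\eps n,n]}\mid\Pi)$ is at mean distance at most $5\eps$ from
$\law(P^*)$, and so is $\law(P_{(-\eps n,n]})$. By stationarity, the left side of
(\ref{eq:vwb}) is at most $10\eps$ for some $N$. \cqfd

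\section{The Bernoulli property for strongly ergodic actions}\label{sec:pos}

Throughout this section we are given:
\begin{itemize}
\item a group $G=L\times D$ and an automorphism $\alpha$, as in Section
\ref{subsec:scu};
\item an action of $G$ on $(X,\mu)$;
\item an automorphism $T$ of $(X,\mu)$ such that, for each $g\in G$, we have
$TgT^{-1}=\alpha(g)$ almost everywhere.
\end{itemize}
The main example is an element $T$ of $G$, with $\alpha$ the conjugation by it.

\begin{theo}\label{theo:pos}
Assume that $L^\dagger\times D_V$ acts strongly ergodically on $X$ for every
compact open subgroup $V$ of $D$. Then $T$ is Bernoulli.
\end{theo}

If the contraction groups of $\alpha$ and $\alpha^{-1}$ generate $G$, then
$L^\dagger\times D_V=G$, and the hypothesis is simply that $G$ acts strongly
ergodically. We first derive the consequences announced in the introduction.

\begin{coro}
Assertion (1) of Theorem \ref{theo:dicho} holds.
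\end{coro}

\dem If $K$ is archimedean, $L=\underline G(K)$ is a connected Lie group with
simple Lie algebra. The ideal generated by $\lie^s+\lie^u$ is nonzero, so
$L^\dagger=L$.

Otherwise, put $D=\underline G(K)$. It is noncompact, because the powers of $a$
are unbounded. Its proper normal subgroups are finite
\cite[Chap.~I, 1.5.6 and 2.3.1]{Mar}, and its proper open subgroups are compact
\cite{Pra}. The normalizer of $D_V$ is open and contains $a$, so it is $D$. Thus
$D_V$ is an infinite normal subgroup, and $D_V=D$. \cqfd

\begin{coro}
Theorem \ref{theo:td} holds.
\end{coro}

\dem Let $T$ be the given element. The orbits of $D_V$ in $D/\Ga$ are open, hence
have positive measure. Since $T$ normalizes $D_V$, it permutes these orbits. By
recurrence, each of them is preserved by a positive power of $T$, and so has full
measure. Thus $D_V$ is transitive, and Lemma \ref{lem:transitif} applies. \cqfd

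\noindent{\bf Remarks.} (1) Let $L$ be connected and semisimple, with finite
centre and no compact factor, and let $\Ga$ be an irreducible lattice. Each simple
factor has a spectral gap on $L/\Ga$, see \cite{KS}. So the hypothesis holds as
soon as $L^\dagger\ne\{e\}$, and we recover the theorem of \cite{Kan} for these
groups. When $L^\dagger=L$, Lemma \ref{lem:transitif} is enough.

(2) For an individual action the hypothesis is not necessary. Ergodic
non-hyperbolic automorphisms of tori are Bernoulli, and are not covered by it.

\medskip
\noindent{\it Proof of Theorem \ref{theo:pos}.} Call a set $E\subset X$ {\it
regular} if there are $C$ and a compact open subgroup $V$ such that
$\mu(gE\triangle E)\le C|g|$ for all $g\in L\times V$.

\begin{lemm}
The regular sets form a dense subalgebra of the measure algebra.
\end{lemm}

\dem Only density needs proof. Given $E_0$, let $\phi=f*1_{E_0}$, where the
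probability density $f$ is the product of a smooth function on $L$ with small
support and of the normalized indicator function of a small $V$. Then $\phi$ is
close to $1_{E_0}$ in $L^1$, and $|\phi(gx)-\phi(x)|\le C|g|$ for
$g\in L\times V$. Choose $c\in(1/3,2/3)$ at which the distribution function of
$\phi$ is differentiable. Then $\mu(|\phi-c|\le r)=O(r)$, so $E=\{\phi>c\}$ is
regular. Moreover $\mu(E\triangle E_0)\le3\|\phi-1_{E_0}\|_1$. \cqfd

Let $P$ be a finite partition into regular sets, viewed as a map on $X$. By (O)
and Proposition \ref{prop:critere}, it suffices to prove $(*)$ for the process
$P_t=P\circ T^t$. Fix $V=V_+V_-$ such that
\begin{equation}\label{eq:regulier}
\mu(P\circ g\ne P)\le C|g|\qquad(g\in L\times V)\;.
\end{equation}

For $\bullet\in\{s,c,u\}$, let $N^\bullet$ be the exponential of a small closed
ball in $\lie^\bullet$. We take these balls so small that the maps
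$(h,u,s)\mapsto hus$ and $(h,u,s)\mapsto uhs$ are diffeomorphisms from a
neighbourhood of $N^c\times N^u\times N^s$ onto open subsets of $L$. Let
$\varphi^\bullet$ be a probability measure on $L^\bullet$ with smooth density,
supported in the interior of $N^\bullet$. By (\ref{eq:normes}), we may take the
support of $\varphi^u$ so small that all products
\begin{equation}\label{eq:produits}
u_0\,\alpha^{-i_1}(u_1)\cdots\alpha^{-i_k}(u_k)\qquad
(u_j\in{\rm supp}\,\varphi^u,\quad0<i_1<\dots<i_k)
\end{equation}
lie in $N^u$. Define probability measures on $G$ by
$$m^u=\varphi^u\otimes{\rm Haar}_{V_+}\;,\qquad m^c=\varphi^c\otimes\delta_e\;,
\qquad m^s=\varphi^s\otimes{\rm Haar}_{V_-}\;.$$
From now on, the constants $C$ depend only on the objects fixed so far.

Let $\Lambda$ be a function of $P_{[0,n]}$, and let $\omega_0$ be the labelled
measure which is the law of $(\Lambda(x),x)$. Given a finite sequence of positive
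integers $R_0,R_1,\dots$, put
$$t_j=2(R_0+\dots+R_{j-1})\;,\qquad\omega_{j+1}=m^u*T^{-2R_j}\omega_j\;,\qquad
\sigma_j=m^c*\omega_j\;.$$
We always assume that $t_j\le n$. For $j\ge1$ we have
\begin{equation}\label{eq:Phi}
\omega_j=\Phi_j*T^{-t_j}\omega_0\;,\qquad
\Phi_j=m^u*\alpha^{t_{j-1}-t_j}(m^u)*\dots*\alpha^{t_1-t_j}(m^u)\;.
\end{equation}
The measure $\Phi_j$ is the product of ${\rm Haar}_{V_+}$ and of an average of
right translates of $\varphi^u$. By (\ref{eq:produits}), this average is supported
in $N^u$, and its density has $C^1$ norm at most $C$.

The first lemma says that $\sigma_j$ is smooth at unit scale, and that $\omega_j$
is smooth at a polynomially small scale. Put $b=(d+1)(d+2)$.

\begin{lemm}\label{lem:lisse}
For $j\ge1$ and $g\in L\times V$, we have
$$\|g\sigma_j-\sigma_j\|\le C(|g|+e^{-\kappa t_j})\;,\qquad
\|g\omega_j-\omega_j\|\le C(n^b|g|+1/n)\;.$$
\end{lemm}

\dem Put $t=t_j$ and $\omega'=T^{-t}\omega_0$. Let $q=(\exp Y,v)$ with $v\in V_-$.
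By (\ref{eq:regulier}),
$$\|q\omega'-\omega'\|=\|\alpha^t(q)\omega_0-\omega_0\|
=2\,\mu(\Lambda\circ\alpha^t(q)\ne\Lambda)\le C\sum_{i=t}^{t+n}\|A^iY\|\;.$$
By (\ref{eq:normes}), this is at most $Ce^{-\kappa t}\|Y\|$ if $Y\in\lie^s$, and
at most $Cn^{d+1}\|Y\|$ if $Y\in\lie^c$.

Hence $\sigma_j$ is within $Ce^{-\kappa t}$ of $\nu*\omega'$, where
$\nu=m^c*\Phi_j*m^s$. The measure $\nu$ is the product of ${\rm Haar}_V$ and of a
measure on $L$, supported in $N^cN^uN^s$, whose density has $C^1$ norm at most
$C$. So $\|\delta_g*\nu-\nu\|\le C|g|$, which gives the first inequality.

For the second, contract $\varphi^c$ and $\varphi^s$ by the factor
$\varrho=n^{-d-2}$ in exponential coordinates. This gives measures $m^c_\varrho$
and $m^s_\varrho$, with the same $D$-components as before. Then $\omega_j$ is
within $C/n$ of $\nu'*\omega'$, where $\nu'=\Phi_j*m^c_\varrho*m^s_\varrho$. The
measure $\nu'$ is the product of ${\rm Haar}_V$ and of a measure supported in
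$N^uN^cN^s$, whose density has $C^1$ norm at most $C\varrho^{-d-1}=Cn^b$. We
conclude as before. \cqfd

The effect of the averaging which leads from $\omega_j$ to $\omega_{j+1}$ is
measured by
$$\Delta_j=\int\|uT^{-2R_j}\omega_j-\omega_{j+1}\|\,dm^u(u)\;.$$

\begin{lemm}\label{lem:decrement}
The following hold, with $\omega_j$ allowed to be any labelled measure.
\begin{enumerate}
\item[(1)] $\Delta_j^2\le2\,(I(\omega_j)-I(\omega_{j+1}))$.
\item[(2)] If $g=(\exp Y,v)$ with $Y\in\lie^u$ and $v\in V_+$, then
$$\|\alpha^{2R_j}(g)\,\omega_j-\omega_j\|\le2\Delta_j+C\|Y\|\;.$$
\end{enumerate}
\end{lemm}

\dem Put $\omega'=T^{-2R_j}\omega_j$. The measures $u\omega'$ and their average
$\omega_{j+1}$ all have the same two marginals. Let $\lambda$ be the product of
these marginals. Then
$$\int\KL(u\omega'|\omega_{j+1})\,dm^u(u)
=\int\KL(u\omega'|\lambda)\,dm^u(u)-\KL(\omega_{j+1}|\lambda)\;.$$
The right side is $I(\omega_j)-I(\omega_{j+1})$, and (1) follows from Pinsker's
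inequality.

For (2), the left side equals $\|g\omega'-\omega'\|$. For every $u$, this is
$$\|ug\omega'-u\omega'\|\le\|ug\omega'-\omega_{j+1}\|+\|u\omega'-\omega_{j+1}\|\;.$$
Integrating in $u$ gives the bound $2\Delta_j+2\|m^u*\delta_g-m^u\|$. The last
norm is at most $C\|Y\|$. \cqfd

\begin{lemm}\label{lem:uniforme}
For every $\eta>0$, there are $\theta(\eta)>0$ and integers $R(\eta)$ and
$n(\eta)$ with the following property. Assume that $j\ge1$ and
$\Delta_j\le\theta(\eta)$.
\begin{enumerate}
\item[(1)] If $R_j\ge R(\eta)$ and $t_j\ge R(\eta)$, then $\beta(\sigma_j)\le\eta$.
\item[(2)] If $R_j\ge n^{1/3}$ and $n\ge n(\eta)$, then $\beta(\omega_j)\le\eta$.
\end{enumerate}
\end{lemm}

\dem For an integer $M\ge1$, consider the compact symmetric sets
\begin{align*}
B^u_M&=\exp\{Y\in\lie^u:\|Y\|\le M\}\times\alpha^M(V_+)\;,\\
B^s_M&=\exp\{Y\in\lie^s:\|Y\|\le M\}\times\alpha^{-M}(V_-)\;.
\end{align*}
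They increase with $M$. As $\alpha^i(V)=\alpha^i(V_+)\alpha^i(V_-)$, their union
over all $M$ generates $L^\dagger\times D_V$. By Baire's theorem, every compact
subset of this group lies in $(B^u_M\cup B^s_M)^M$ for some $M$. The map
$g\mapsto\|g\omega-\omega\|$ is subadditive. So Proposition \ref{prop:etiquettes}
gives $M$ and $\theta>0$ such that, for every labelled measure $\omega$,
\begin{equation}\label{eq:mautner}
\sup_{g\in B^u_M\cup B^s_M}\|g\omega-\omega\|\le3\theta\quad\Longrightarrow\quad
\beta(\omega)\le\eta\;.
\end{equation}
Put $\theta(\eta)=\theta$ and $R=R_j$; we may assume $R\ge M$. Let $\tau$ be
$\sigma_j$ in case (1) and $\omega_j$ in case (2). We apply (\ref{eq:mautner}) to
$T^{-R}\tau$. We must therefore bound $\|\alpha^R(g)\tau-\tau\|$.

Let $g\in B^u_M$ and $h\in N^c$. By (\ref{eq:normes}),
$$h^{-1}\alpha^R(g)h=\alpha^{2R}(\exp Y',v')\;,\qquad
Y'\in\lie^u,\quad\|Y'\|\le CMe^{-\kappa R},\quad v'\in V_+\;.$$
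Lemma \ref{lem:decrement} (2) gives
$\|\alpha^R(g)h\omega_j-h\omega_j\|\le2\theta+CMe^{-\kappa R}$. Taking $h=e$, or
integrating in $h$, we get the same bound for $\|\alpha^R(g)\tau-\tau\|$.

Let $g\in B^s_M$. Then $\alpha^R(g)\in L\times V$ and
$|\alpha^R(g)|\le CMe^{-\kappa R}$. By Lemma \ref{lem:lisse}, the norm
$\|\alpha^R(g)\tau-\tau\|$ is at most $C(Me^{-\kappa R}+e^{-\kappa t_j})$ in case
(1), and at most $C(n^bMe^{-\kappa R}+1/n)$ in case (2).

All these bounds are at most $3\theta$ when $R(\eta)$ and $n(\eta)$ are large
enough. \cqfd

We can now prove $(*)$. Given $\eps\in(0,1)$, put
$$\eta=\frac{\theta(\eps/2)}5\;,\qquad R=R(\eta)\;,\qquad
\delta=\frac{\eps\,\theta(\eta)^2}{17R}\;.$$
Assume that $I(\omega_0)=H(\Lambda)\le\delta n$. All the estimates below hold for
$n$ large, uniformly in $\Lambda$. The entropy decrement is used twice. The first
use reduces the information from $\delta n$ to $O(\log n)$, and the second removes
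what is left.

\medskip
{\it First step.} Take $R_j=R$ for $0\le j\le J=\lfloor\eps n/(8R)\rfloor$. By
Lemma \ref{lem:decrement} (1), there is $j\in[1,J]$ with
$\Delta_j^2\le2\delta n/J\le\theta(\eta)^2$. We fix such a $j$. By Lemma
\ref{lem:uniforme} (1), we have $\beta(\sigma_j)\le\eta$.

Cut $N^c$ into at most $Cn^{d(b+1)}$ Borel sets of diameter at most $n^{-b-1}$,
and move the $m^c$-mass of each set to one of its points. Let $\wt m$ be the
finitely supported measure so obtained. By Lemma \ref{lem:lisse} and the left
invariance of the metric, $\|\wt m*\omega_j-\sigma_j\|\le C/n$. Hence
$\beta(\wt m*\omega_j)\le2\eta$.

Let $(\Lambda,y)$ have law $\omega_j$, and let $h$ be independent of it, with law
$\wt m$. By (C), there is $\wt\Lambda$, independent of $hy$, with
$\PP(\wt\Lambda\ne\Lambda)\le\eta$. The law $\wt\omega_j$ of $(\wt\Lambda,y)$ is a
labelled measure, and
$$\|\wt\omega_j-\omega_j\|\le2\eta\;,\qquad
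I(\wt\omega_j)\le I(\wt\Lambda;hy,h)\le H(h)\le C\log n\;.$$

\medskip
{\it Second step.} Keep $R_0,\dots,R_{j-1}$, and hence $\omega_j$. Put
$N=\lceil n^{1/3}\rceil$, and continue the sequence with $R_k=N$ for
$j\le k<j+N$. All the times $t_k$ are at most $\eps n/4+2N^2\le\eps n/2$. Define
$\wt\omega_k$ and $\wt\Delta_k$ by the same formulas as $\omega_k$ and $\Delta_k$,
starting from $\wt\omega_j$. By Lemma \ref{lem:decrement} (1), there is
$k\in[j,j+N)$ with $\wt\Delta_k^2\le C(\log n)/N$. Averaging does not increase
distances, so
$$\Delta_k\le\wt\Delta_k+2\|\wt\omega_j-\omega_j\|\le5\eta=\theta(\eps/2)\;.$$
By Lemma \ref{lem:uniforme} (2), we get $\beta(\omega_k)\le\eps/2$.

\medskip
{\it Conclusion.} Put $t=t_k$. Let $x$ have law $\mu$, let $u$ be independent of
$x$ with law $\Phi_k$, and put $x'=\alpha^t(u)x$. By (\ref{eq:Phi}), the pair
$(\Lambda(x),x')$ has law $T^t\omega_k$. Hence $\beta(\Lambda(x),x')\le\eps/2$.

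For $i\le-\eps n$, we have $T^ix'=\alpha^{i+t}(u)T^ix$, where $i+t\le-\eps n/2$ and
$u\in N^u\times V_+$. By (\ref{eq:normes}) and (\ref{eq:regulier}),
$$\PP\big(P_{(-\infty,-\eps n]}(x')\ne P_{(-\infty,-\eps n]}(x)\big)
\le C\sum_{l\ge\eps n/2}e^{-\kappa l}\;,$$
which tends to $0$. Therefore $\beta(\Lambda,P_{(-\infty,-\eps n]})\le\eps$ for
large $n$. This proves $(*)$, and Theorem \ref{theo:pos}. \cqfd

\section{Actions which are not strongly ergodic}\label{sec:neg}

The following result contains assertion (2) of Theorem \ref{theo:dicho}.

\begin{theo}\label{theo:neg}
Let $G$ be a locally compact second countable group, and $a\in G$. Let $G$ act on
$(X,\mu)$ ergodically but not strongly ergodically. Then $X$ has an ergodic
extension $Y$, weakly contained in $X$, on which $a$ is not loosely Bernoulli.
\end{theo}

\dem If $a$ is not ergodic on $X$, take $Y=X$. We now assume that it is ergodic.
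A point of $Y$ will carry labels $\ell_0,\ell_1,\dots$, and the value of
$\ell_{k+1}$ will determine the time scale on which $\ell_k$ varies.

Put $m_k=2^{k+10}$, $F_k=\{1,\dots,m_k\}$ and $\eps_k=m_{k+1}^{-3}$. Let $(Q_k)$ be
an increasing sequence of compact sets whose interiors cover $G$, and $(E_k)$ a
sequence of sets generating the $\sigma$-algebra of $X$. For $k\ge0$ and
$i\in F_{k+1}$, in lexicographic order, we choose a map $s_{k,i}:X\to F_k$ and
then an integer $r_{k,i}$, which is a proper multiple of all the earlier ones. Let
$\A_k$ be the finite partition generated by $E_0,\dots,E_k$ and the maps $s_{l,i}$
with $l<k$. We require the following.
\begin{enumerate}
\item[(1)] The map $s_{k,i}$ is uniformly distributed and independent of $\A_k$.
\item[(2)] We have $\mu(s_{k,i}\circ g\ne s_{k,i})\le\eps_k$ for all $g\in Q_k$.
\item[(3)] Let $r$ be the last integer chosen before $s_{k,i}$, with $r=1$ at the
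start. Outside a set of measure $\eps_k$, the sequence
$(s_{k,i}(a^tx))_{0\le t<r}$ is constant.
\item[(4)] Outside a set of measure $\eps_k$, the empirical distribution of
$(\A_k,s_{k,i})(a^tx)$ for $0\le t<r_{k,i}$ is within $1/m_k$ of the law of
$(\A_k,s_{k,i})$.
\end{enumerate}
Lemma \ref{lem:lent} provides (1)--(3), and the ergodic theorem provides (4).

\medskip
{\it The extension.} Let $S_k(x):F_{k+1}\to F_k$ be the map $i\mapsto s_{k,i}(x)$,
and put
$$Y=\Big\{(x,\ell)\in X\times\prod_{k\ge0}F_k\;:\;
\ell_k=S_k(x)(\ell_{k+1})\text{ for all }k\Big\}\;.$$
For $p\ge k$, let $\pi_k^p(x)$ be the image of the uniform measure on $F_p$ under
$S_k(x)\circ\dots\circ S_{p-1}(x)$. By (1), the sequence $(\pi_k^p)_{p\ge k}$ is a
bounded martingale for the filtration $(\A_p)$. Its limits $\pi_k(x)$ satisfy
$S_k(x)_*\pi_{k+1}(x)=\pi_k(x)$. So they define a probability measure $\nu_x$ on
the fibre of $Y$ over $x$, and we put $\nu=\int\nu_x\,d\mu(x)$.

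The finite partitions $\B_k=(\A_k,\ell_k)$ of $Y$ increase and generate the
$\sigma$-algebra. Since $\EE(\pi_k\mid\A_k)$ is uniform,
\begin{equation}\label{eq:loi}
\law_\nu(\A_k,\ell_k)=\law_\mu(\A_k,s_{k,i})\qquad\text{for every }i\in F_{k+1}\;.
\end{equation}

Let $g\in G$. By (2) and the Borel--Cantelli lemma, for almost every $x$ we have
$S_k(gx)=S_k(x)$ for all large $k$, and hence $\pi_k(gx)=\pi_k(x)$ for all large
$k$. Define $g(x,\ell)=(gx,\ell')$, where $\ell'$ is the unique point of the fibre
over $gx$ which agrees with $\ell$ at all large indices. This map sends $\nu_x$ to
$\nu_{gx}$, so it preserves $\nu$. It is jointly measurable, and for all $g,g'$ we
have $(gg')y=g(g'y)$ almost everywhere. By Mackey's point realization theorem
\cite{Mac}, it defines an action of $G$ on $(Y,\nu)$, up to null sets. This action
extends the one on $X$.

\medskip
{\it Weak containment.} It suffices to consider the maps $\B_k$. Given a compact
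set $Q$ and $\eps>0$, choose $q\ge k$ with $Q\subset Q_q$ and
$\sum_{l\ge q}m_{l+1}\eps_l<\eps$. For $p\ge q$, define labels on $X$ by
$\ell^p_p(x)=s_{p,1}(x)$ and $\ell^p_l(x)=S_l(x)(\ell^p_{l+1}(x))$ for $l<p$. Put
$\B'=(\A_k,\ell^p_k)$.

Let $g\in Q$. Outside a set of measure $\eps$, we have $S_l(gx)=S_l(x)$ for all
$l\ge q$. Then $(\B_k(y),\B_k(gy))$ is a fixed function of
$(\A_q(x),\A_q(gx),\ell_q)$, and $(\B'(x),\B'(gx))$ is the same function of
$(\A_q(x),\A_q(gx),\ell^p_q(x))$. By compactness of $Q$, when $p$ is large each map
$\A_q\circ g$, $g\in Q$, agrees with an $\A_p$-measurable map outside a set of
measure $\eps$. By (\ref{eq:loi}), the pairs $(\A_p,\ell_q)$ and $(\A_p,\ell^p_q)$
have the same law. So the laws of $(\B_k,\B_k\circ g)$ and $(\B',\B'\circ g)$ are
within $8\eps$ of each other.

\medskip
{\it Ergodicity.} An {\it $r$-interval} is an interval $[cr,(c+1)r)$ with
$c\in\ZZ$. Put $N_k=r_{k,m_{k+1}}$. We say that a time $t$ is {\it $k$-good} for
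$y=(x,\ell)$ if, along the $a$-orbit of $y$,
\begin{itemize}
\item $\ell_{k+1}$ is constant on the $N_k$-interval containing $t$;
\item for every $i$, the estimate in (4) holds on the $r_{k,i}$-interval
containing $t$;
\item for every $j\ge2$, the map $s_{k,j}$ is constant on the $r_{k,j-1}$-interval
containing $t$.
\end{itemize}
Otherwise $t$ is {\it $k$-bad}. The first condition holds when all the $S_l$ with
$l>k$ are constant on that interval. By (3) and (4), a given time is $k$-bad with
probability at most
\begin{equation}\label{eq:mauvais}
\sum_{l>k}m_{l+1}\eps_l+2m_{k+1}\eps_k\le\frac3{m_{k+1}^2}\le\frac1{m_k}\;.
\end{equation}
When $\ell_{k+1}=i$, we have $\B_k=(\A_k,s_{k,i})$. By (\ref{eq:loi}) and
(\ref{eq:mauvais}), the empirical distribution of $\B_k(a^ty)$ for $0\le t<N_k$ is
therefore at mean distance at most $3/m_k$ from the law of $\B_k$. So, for each set
measurable with respect to some $\B_l$, the Birkhoff averages along $(N_k)$ converge
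in $L^1$ to its measure. Thus $a$, and hence $G$, is ergodic on $Y$.

\medskip
{\it Failure of the loosely Bernoulli property.} Fix $p\ge1$. Put $n=N_{p-1}$ and
$w(y)=(\ell_0(a^ty))_{0\le t<n}$. Let $E$ be the set of $y$ for which there are at
most $n/128$ couples $(k,t)$, with $k<p$ and $0\le t<n$, such that $t$ is $k$-bad.
Since $\sum_k1/m_k=1/512$, we have $\nu(E)\ge3/4$. If $y\in E$, then $\ell_p(a^ty)$
is constant for $0\le t<n$, since otherwise all these times would be $(p-1)$-bad.

\begin{lemm}\label{lem:feldman}
If $y,y'\in E$ and $\ell_p(y)\ne\ell_p(y')$, then $\bar f(w(y),w(y'))\ge31/32$.
\end{lemm}

\dem A common subsequence is a set of pairs $(t,t')$, strictly increasing in both
coordinates, with $\ell_0(a^ty)=\ell_0(a^{t'}y')$. Discard the pairs for which $t$
is $k$-bad for $y$, or $t'$ is $k$-bad for $y'$, for some $k<p$. There are at most
$n/64$ of them. Define the {\it level} of a remaining pair as the largest $k<p$
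with $\ell_k(a^ty)=\ell_k(a^{t'}y')$.

Let us count the pairs of level $k$. By monotonicity, they lie in at most $2n/N_k$
products of two $N_k$-intervals. In a product which contains such a pair,
$\ell_{k+1}$ has a constant value $i$ on the first interval, and a constant value
$j\ne i$ on the second. By symmetry, assume that $i<j$, and put $r=r_{k,i}$. The
pairs in this product lie in at most $2N_k/r$ products $J\times J'$ of two
$r$-intervals. Suppose that $J\times J'$ contains one of them. Then
$\ell_k=s_{k,j}$ is constant on $J'$, because $r$ divides $r_{k,j-1}$. On $J$, the
label $\ell_k=s_{k,i}$ takes this value at most $2r/m_k$ times. So the number of
pairs of level $k$ is at most
$$\frac{2n}{N_k}\cdot\frac{2N_k}r\cdot\frac{2r}{m_k}=\frac{8n}{m_k}\;.$$
The common subsequence therefore has length at most $n/64+8n/512=n/32$. \cqfd

For a word $w$ of length $n$, let $\phi(w)$ be its $\bar f$-distance to the set
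$\{w(y):y\in E,\ \ell_p(y)\le m_p/2\}$. The label $\ell_p$ is uniformly
distributed. By Lemma \ref{lem:feldman}, each of the events $\phi(w(y))=0$ and
$\phi(w(y))\ge31/32$ has probability at least $1/4$. For independent $y,y'$, we get
\begin{equation}\label{eq:ecart}
\EE\,|\phi(w(y))-\phi(w(y'))|\ge\tfrac18\cdot\tfrac{31}{32}>\tfrac19\;.
\end{equation}

Suppose that the process $(\ell_0\circ a^t)_{t\in\ZZ}$ is loosely Bernoulli. Let $N$
be given by the definition for $\eps=1/100$. Couple its successive blocks of length
$N$, conditionally on their pasts, optimally with blocks having the unconditional
law. Completing with a fixed letter, we obtain a word $\wt w$ of length $n$, made of
independent blocks, with $\EE\,\bar f(w(y),\wt w)\le1/100+N/n$. Changing one block
changes $\phi(\wt w)$ by at most $N/n$. Hence the variance of $\phi(\wt w)$ is at
most $N/n$. As $\phi$ is $1$-Lipschitz, the left side of (\ref{eq:ecart}) is at most
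$$\frac2{100}+\frac{2N}n+\sqrt{\frac{2N}n}\;.$$
For $p$ large, this contradicts (\ref{eq:ecart}). The proof of Theorem
\ref{theo:neg}, and with it that of Theorems \ref{theo:T} and \ref{theo:dicho}, is
complete. \cqfd

\begin{thebibliography}{ORW}
{\small

\bibitem[Aus]{Aus}
T.~Austin, {\it Measure concentration and the weak Pinsker property},
Publ. Math. IH\'ES {\bf 128} (2018) 1--119.

\bibitem[BHV]{BHV}
B.~Bekka, P.~de la Harpe, A.~Valette, {\it Kazhdan's property (T)},
Cambridge Univ. Press, 2008.

\bibitem[BL]{BL}
B.~Bekka, A.~Lubotzky, {\it Lattices with and lattices without spectral gap},
Groups Geom. Dyn. {\bf 5} (2011) 251--264.

\bibitem[BP]{BP}
A.~Broise-Alamichel, F.~Paulin, {\it Sur le codage du flot g\'eod\'esique dans un
arbre}, Ann. Fac. Sci. Toulouse Math. {\bf 16} (2007) 477--527.

\bibitem[CW]{CW}
A.~Connes, B.~Weiss, {\it Property T and asymptotically invariant sequences},
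Israel J. Math. {\bf 37} (1980) 209--210.

\bibitem[Dan]{Dan}
S.G.~Dani, {\it Bernoullian translations and minimal horospheres on homogeneous
spaces}, J. Indian Math. Soc. {\bf 40} (1976) 245--284.

\bibitem[DKR]{DKR}
D.~Dolgopyat, A.~Kanigowski, F.~Rodriguez Hertz, {\it Exponential mixing implies
Bernoulli}, Ann. of Math. {\bf 199} (2024) 1225--1292.

\bibitem[Fel]{Fel}
J.~Feldman, {\it New K-automorphisms and a problem of Kakutani},
Israel J. Math. {\bf 24} (1976) 16--38.

\bibitem[FW]{FW}
A.~Furman, B.~Weiss, {\it On the ergodic properties of Cartan flows in ergodic
actions of ${\rm SL}_2(\RR)$ and ${\rm SO}(n,1)$}, Erg. Theo. Dyn. Sys. {\bf 17}
(1997) 1371--1382.

\bibitem[JS]{JS}
V.F.R.~Jones, K.~Schmidt, {\it Asymptotically invariant sequences and approximate
finiteness}, Amer. J. Math. {\bf 109} (1987) 91--114.

\bibitem[KV]{KV}
V.A.~Kaimanovich, A.M.~Vershik, {\it Random walks on discrete groups: boundary and
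entropy}, Ann. Probab. {\bf 11} (1983) 457--490.

\bibitem[Kal]{Kal}
S.~Kalikow, {\it $T,T^{-1}$ transformation is not loosely Bernoulli},
Ann. of Math. {\bf 115} (1982) 393--409.

\bibitem[Kan]{Kan}
A.~Kanigowski, {\it Bernoulli property for homogeneous systems}, arXiv:1812.03209.

\bibitem[KS]{KS}
D.~Kelmer, P.~Sarnak, {\it Strong spectral gaps for compact quotients of products
of ${\rm PSL}(2,\RR)$}, J. Eur. Math. Soc. {\bf 11} (2009) 283--313.

\bibitem[Mac]{Mac}
G.W.~Mackey, {\it Point realizations of transformation groups},
Illinois J. Math. {\bf 6} (1962) 327--335.

\bibitem[Mar]{Mar}
G.A.~Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mrt]{Mrt}
K.~Marton, {\it Bounding $\bar d$-distance by informational divergence: a method to
prove measure concentration}, Ann. Probab. {\bf 24} (1996) 857--866.

\bibitem[Moz]{Moz}
S.~Mozes, {\it Actions of Cartan subgroups}, Israel J. Math. {\bf 90} (1995)
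253--294.

\bibitem[Orn]{Orn}
D.~Ornstein, {\it Ergodic theory, randomness, and dynamical systems},
Yale Univ. Press, 1974.

\bibitem[ORW]{ORW}
D.~Ornstein, D.~Rudolph, B.~Weiss, {\it Equivalence of measure preserving
transformations}, Mem. Amer. Math. Soc. {\bf 262} (1982).

\bibitem[OW1]{OW1}
D.~Ornstein, B.~Weiss, {\it Geodesic flows are Bernoullian},
Israel J. Math. {\bf 14} (1973) 184--198.

\bibitem[OW2]{OW2}
D.~Ornstein, B.~Weiss, {\it Finitely determined implies very weak Bernoulli},
Israel J. Math. {\bf 17} (1974) 94--104.

\bibitem[Pra]{Pra}
G.~Prasad, {\it Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a
theorem of Tits}, Bull. Soc. Math. France {\bf 110} (1982) 197--202.

\bibitem[Rud]{Rud}
D.~Rudolph, {\it Asymptotically Brownian skew products give non-loosely Bernoulli
K-automorphisms}, Invent. Math. {\bf 91} (1988) 105--128.

\bibitem[Wil]{Wil}
G.~Willis, {\it The structure of totally disconnected, locally compact groups},
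Math. Ann. {\bf 300} (1994) 341--363.

}
\end{thebibliography}
\end{document}
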